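\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\rz}{\mathbb R}
\newcommand{\cz}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\dz}{\mathbb D}
\newcommand{\R}{\mathcal R}
\newcommand{\B}{\mathcal B}
\newcommand{\ov}{\overline}
\newcommand{\pr}{\noindent{\em Proof:\quad}}
\newcommand{\qed}{\hfill$\Box$\par\medskip}

\begin{document}
\title{Wild Cantor attractors for real polynomial diffeomorphisms of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and statements of theorems}

A basic problem in dissipative dynamics, going back to Milnor \cite{Mi}, is to decide which sets can attract a set of orbits of positive Lebesgue measure. Bruin, Keller, Nowicki and van Strien \cite{BKNS} found unimodal polynomials with a Cantor set which attracts almost every orbit, although it is not a solenoid and does not attract a topologically generic orbit. Such a set is called a wild attractor. Whether diffeomorphisms of surfaces, and H\'enon maps in particular, can have wild attractors is asked in \cite{vS}. We construct them for H\'enon maps of high degree.

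Let $\Sigma\subset\{0,1\}^{\zz}$ be the Fibonacci shift, that is, the minimal subshift generated by the substitution $s\colon 0\mapsto 01,\ 1\mapsto 0$.

\bigskip\noindent
{\bf Main Theorem}
{\em There exist $d_0$ and $b_0>0$ with the following property. For each $d\ge d_0$ and each real $b$ with $0<|b|<b_0$ there is a real polynomial $p$ of degree $d$ such that
$$H(x,y)=(p(x)-by,\,x)$$
has an invariant Cantor set $X\subset\rz^2$ for which
\begin{enumerate}
\item $H|X$ is topologically conjugate to the Fibonacci shift;
\item the set of points $z\in \rz^2$ with $\omega(z)=X$ has positive area;
\item each point of $X$ lies in the closure of the basin of an attracting fixed point.
\end{enumerate}}
\bigskip

So $X$ is a minimal Cantor set, is an attractor in Milnor's sense, and is not a solenoid. This is what we mean by {\em wild}, as in \cite{Ji}. By the third property, $X$ is not Lyapunov stable and its basin is not dense in any open set which meets $X$. Since $\Sigma$ is uniquely ergodic, $H$ has a physical measure of zero entropy which lives neither on a periodic orbit nor on an adding machine.

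Two things are not proved here. First, we say nothing about the quadratic H\'enon family. Secondly, one can ask in addition that the whole basin of $X$ be meagre, as it is in dimension one. We show only that the basin is nowhere dense unless $H$ has a wandering open set, see Remark~\ref{wand}.

Wild attractors in dimension one have been studied further in \cite{AL}, \cite{DG} and \cite{Ji}. For H\'enon-like maps, minimal Cantor attractors have been obtained by renormalization in \cite{CEK}, \cite{GST}, \cite{CLM}, \cite{Ha} and \cite{CLPY}. All of these are solenoids: they lie in nested periodic domains, and an orbit which enters such a domain cannot leave. Other exotic attractors come from wandering domains near homoclinic tangencies, see \cite{KS} and, for polynomial automorphisms, \cite{BB}. To our knowledge, no analytic surface diffeomorphism with a wild Cantor attractor was known.

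Our examples are built on the self-similar Fibonacci map $g$ of high critical order. It sends two subintervals of an interval $T$ into $T$, and one of its return maps to a smaller interval $\lambda T$ is a scaled copy of $g$. The scaled copies of $g$ fit together to form a map $\Phi$ of the real line. An orbit of $\Phi$ moves between the scales in both directions, and we need to know how fast it goes inwards.

\bigskip\noindent
{\bf Theorem A}\,\,
{\em Almost every point of $T$ enters $\lambda T$ under iteration of $\Phi$, and the entry time is an integrable function on $T$.}

\bigskip
Next we perturb $g$ into the plane.

\bigskip\noindent
{\bf Theorem B}\,\,
{\em The renormalization of $g$ extends to an analytic operator $\R$, defined near a fixed point $F_*$ in a Banach space of two-dimensional maps. For all large $d$ and all small $b\ne0$ there is a real polynomial $p$ of degree $d$ such that all renormalizations of $H$ are defined and converge to $F_*$ exponentially fast.}

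\bigskip\noindent
{\bf Theorem C}\,\,
{\em A map $H$ as in Theorem B has an invariant Cantor set $X$ with properties 1 and 2 of the Main Theorem.}

\bigskip
Here is an outline of the proofs. Our tool is the method by which Levin and van Strien \cite{LS} proved local connectivity of real Julia sets. Real Koebe space and the Schwarz Lemma for Poincar\'e discs extend a first return map to the complex plane, and keep the complex pullbacks as small as the real ones. We use this twice. It makes $\R$ a compact operator, so that its stable manifold has finite codimension and therefore meets a polynomial family. It also makes the pieces which define $X$ shrink to points. We never need hyperbolicity of $\R$.

Two difficulties do not arise for solenoids. The Fibonacci orbit reaches the critical point with two different pasts, so in the plane one needs two boxes at each level. Moreover, the boxes trap nothing, and an orbit can fall back any number of levels. By Theorem A, all but a summable proportion of points pass level $n$ in at most $\varepsilon n$ steps. This is too short a time for an exponentially small error to matter.

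Several ideas are borrowed. Treating a H\'enon map as a perturbation of a degenerate fixed point of renormalization goes back to \cite{CEK}, \cite{GST} and \cite{CLM}. Lemma~\ref{xi} is an argument of Avila and Lyubich \cite{AL}. That transience of a random walk survives asymptotically small perturbations was shown, in dimension one, by Moreira and Smania \cite{MoS}.

Section 2 contains the results we quote and Section 3 the complex bounds. Theorems A and B are proved in Sections 4 and 5, Theorem C in Sections 6 and 7, and the Main Theorem in Section 8.

\section{Some notation and some background}

For an open interval $A$, let $\cz_A=\cz\setminus(\rz\setminus A)$ and let $D_*(A)$ be the round disc with diameter $A$. We write $|A|$ for Lebesgue measure and $\dz$ for the unit disc. The symbols $\sigma,\tau$ denote letters in $\{0,1\}$, and $\bar\tau=1-\tau$. Positive constants $c,C$ may change from line to line.

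Let $T=(-\beta,\beta)$, and let $I^0\ni0$ and $I^1$ be open intervals with disjoint closures contained in $T$. Consider maps $g\colon I^0\cup I^1\to T$, analytic on the closures of these intervals, such that
\begin{itemize}
\item $g$ maps $I^1$ diffeomorphically onto $T$;
\item on $I^0$ one has $g(x)=\phi(x^\ell)$, where $\ell$ is even and $\phi$ is a diffeomorphism onto $T$, and $g(\partial I^0)\subset\partial T$;
\item $\phi^{-1}$ and $(g|I^1)^{-1}$ extend univalently to $\cz_T$.
\end{itemize}
Suppose that $g(0)\in I^1$ and $g^2(0),g^3(0)\in I^0$. The first return map to $I^0$ equals $g^2$ on the component of its domain containing $0$, and equals $g$ on the component containing $g^2(0)$. Its restriction to these two components is the {\em Fibonacci renormalization} of $g$, see \cite{LM}.

\begin{theo}\label{quoted}
For each sufficiently large even $\ell$ there is a map $g$ as above such that
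\begin{enumerate}
\item the second Fibonacci renormalization of $g$ is defined and is linearly conjugate to $g$;
\item the set $K$ of points at which all iterates of $g$ are defined has positive length.
\end{enumerate}
\end{theo}

The map in the first statement is the limit of the even renormalizations of the real Fibonacci polynomial $x^\ell+c_1$, see \cite{Bu} and \cite{Sm}. (It first appeared in \cite{SN}. The area theorem of that preprint has a gap and is not used here.) The second statement is the theorem of \cite{BKNS}, in the form given for maps with two branches in \cite{AL}. We fix such a map $g$.

Let $T^{(j)}$ be the range of the $j$-th renormalization. Then $T^{(j+1)}$ is the component containing $0$ of the domain of the first return map to $T^{(j)}$. The two branches of the $j$-th renormalization are first return maps of $g$ to $T^{(j)}$, with itineraries $s^j(0)$ and $s^j(1)$. Let $P$ be the closure of the orbit of $0$. We use the following standard facts, see \cite[Chapters III--V]{MS}.
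\begin{itemize}
\item[(S1)] Each $T^{(j)}$ is {\em nice}: the orbits of its endpoints never enter it. The set $P$ is a compact subset of $K$, and $P\cap T^{(j)}$ is the corresponding set for the $j$-th renormalization.
\item[(S2)] The maximal length of a component of $g^{-t}(T)$ tends to zero as $t\to\infty$.
\item[(S3)] For each $j$, the measure of the set of points whose first $t$ iterates are defined and avoid $T^{(j)}$ decays exponentially in $t$.
\end{itemize}
Here (S2) comes from the absence of wandering intervals and periodic attractors, and (S3) from Ma\~n\'e's theorem.

If $k$ is a positive multiple of $4$, then the $k$-th renormalization is $x\mapsto\lambda g(x/\lambda)$ for some $\lambda=\lambda(k)\in(0,1)$. Moreover
$$T^{(k)}=\lambda T\quad\mbox{and}\quad T^{(k-1)}=\lambda T',$$
where $T'\supset\ov T$ does not depend on $k$. Put $\theta=s^k$. The word $\theta(\tau)$ begins with $0$ and ends with $\bar\tau\tau$.

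\begin{lemma}\label{schwarz}
{\rm (Compare \cite[Lemma 2.1]{LS}.)} If $g^t$ maps $A'$ diffeomorphically onto $A\subset T$, then its inverse extends to a univalent map $\cz_A\to\cz_{A'}$ which sends $D_*(A)$ into $D_*(A')$.
\end{lemma}
\pr The inverse is a composition of the maps $(g|I^1)^{-1}$ and $\pm(\phi^{-1})^{1/\ell}$. Each is univalent on the relevant slit plane and keeps non-real points non-real. The disc $D_*(A)$ is a neighbourhood of $A$ of fixed radius in the Poincar\'e metric of $\cz_A$, so the Schwarz Lemma applies. \qed

In particular the Koebe Distortion Theorem applies to these inverse branches. The space it needs is provided by the following well-known lemma.

\begin{lemma}\label{entry}
Let $j\ge1$ and suppose that $x$ first enters $T^{(j)}$ at time $t$. Then $g^t$ maps an interval containing $x$ diffeomorphically onto $T^{(j-1)}$.
\end{lemma}
\pr Pull $T^{(j-1)}$ back along the orbit of $x$. Suppose that the pullback at some time $i<t$ contains $0$. Since $T^{(j-1)}$ is nice, this pullback lies in the central component $T^{(j)}$ of the domain of the first return map to $T^{(j-1)}$. Then $g^i(x)\in T^{(j)}$, a contradiction. \qed

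\section{Complex bounds for the return maps}

Let $V=D_*(T')$. For $\delta>0$, let $U_\tau$ and $U_\tau^+$ be the $\delta$- and $2\delta$-neighbourhoods of $I^\tau$ in $\cz$. Let $\Delta_\pm$ be the closed discs of radius $\delta$ around $\pm\beta$. Fix $\delta$ so small that
\begin{itemize}
\item $\ov{U_0^+},\ \ov{U_1^+},\ \Delta_+,\ \Delta_-$ are disjoint subsets of $V$;
\item $g$ is holomorphic near $\ov{U_\tau^+}$ and maps this set into $V$;
\item the distance from $P$ to $\partial I^0\cup\partial I^1$ exceeds $\delta$.
\end{itemize}
Let $P_\tau$ be the $\delta/2$-neighbourhood of $P\cap I^\tau$ in $\cz$. Then $\ov{P_\tau}\subset U_\tau$ and $\ov{P_\tau}\cap\rz\subset I^\tau$.

\begin{prop}\label{cb}
Let $k$ be a large multiple of $4$ and write $\theta(\tau)=w_0\dots w_{q-1}$. Then $\lambda\ov V\subset P_0$, and for $z\in\ov{U_\tau^+}$,
$$g^j(\lambda z)\in P_{w_j}\quad(0\le j<q),\qquad g^q(\lambda z)=\lambda g(z).$$
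The last of these $q$ steps has an inverse branch $\psi_\tau$ which is univalent near $\lambda\ov V$ and takes values in $U_\tau$.
\end{prop}
\pr The first inclusion holds because $0\in P$ and $\lambda\to0$ as $k\to\infty$. On $\lambda I^\tau$ the map $g^q$ is the first return to $\lambda T$. By Lemma~\ref{entry} there are intervals $A_j\supset g^j(\lambda I^\tau)$, $1\le j\le q$, such that $A_q=\lambda T'$ and $g\colon A_j\to A_{j+1}$ is a diffeomorphism.

Each $A_j$ meets $P$ and is a component of $g^{-t}(T)$ for some $t\ge k-1$. By (S2) the lengths $|A_j|$ tend to zero uniformly as $k\to\infty$. So $D_*(A_j)\subset P_{w_j}$ for $1\le j<q$ when $k$ is large.

By Lemma~\ref{schwarz}, the inverse $h_j$ of $g^{q-j}\colon A_j\to A_q$ maps $\lambda V=D_*(A_q)$ into $D_*(A_j)$. The identities
$$g(\lambda z)=h_1(\lambda g(z))\quad\mbox{and}\quad g\circ h_j=h_{j+1}$$
hold on real intervals. By analytic continuation they hold on $\ov{U_\tau^+}$ and on $\lambda V$ respectively. This proves the displayed statement. Finally $\psi_\tau=h_{q-1}$ is a single inverse branch of $g$, and $g(0)\in I^1$. So $\psi_\tau$ is univalent on a fixed disc around $0$. \qed

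From now on $k$, $\lambda$ and $\theta$ are fixed.

\section{Real bounds for the entry time: the proof of Theorem A}

For $n\in\zz$ put
$$T_n=\lambda^nT,\qquad D_n=\lambda^n(I^0\cup I^1),\qquad g_n(x)=\lambda^ng(\lambda^{-n}x).$$
If $m<n$, then $g_n$ is the restriction to $D_n$ of the first return map of $g_m$ to $T_n$. We call the three components of $T_n\setminus\ov{D_n}$ the {\em gaps of level $n$}. Define
$$\Phi=g_n\ \mbox{ on }D_n\setminus\ov{T_{n+1}},\qquad
\Phi=g_{n-1}\ \mbox{ on the gaps of level }n.$$
This defines $\Phi$ on $\rz$ outside a countable set, and $\Phi$ commutes with multiplication by $\lambda$.

For $m$ negative enough, a finite orbit of $\Phi$ is an orbit of $g_m$ with some points left out. A step of $g_n$ leaves out only points which lie outside $T_n$ and in no gap. So the two orbits visit the same gaps, and they first enter each $T_n$ at the same point.

\begin{lemma}\label{markov}
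\begin{enumerate}
\item If $x$ first enters $T_n$ at time $t$, then $\Phi^t$ maps an interval around $x$ diffeomorphically onto $T_n$.
\item If $\Phi^t(x)$ lies in a gap $\Gamma$, then $\Phi^t$ maps an interval around $x$ diffeomorphically onto $\Gamma$.
\end{enumerate}
In both cases each earlier image of this interval lies in one gap or in one component of some $D_j\setminus\ov{T_{j+1}}$, and the distortion of $\Phi^t$ is at most $C$.
\end{lemma}
\pr Let $z$ be an endpoint of $T_l$ or of a component of $D_l$. For each $j\le l$, the $g_j$-orbit of $z$ ends on $\partial D_j\cup\partial T_j$, and afterwards $z$ never returns to $T_j$. Hence $z$ never enters a gap, and never enters $T_{l+1}$. An endpoint of $T_n$ never enters $T_n$. So the pullbacks in question contain no point of discontinuity of $\Phi$.

In the first case Lemma~\ref{entry} gives the Koebe space $\lambda^nT'$. For the second case, note that $\lambda^jP$ is compact and is disjoint from the closures of all gaps. By (S1) and self-similarity, the critical orbits of the maps $g_m$ stay at distance at least $c|\Gamma|$ from $\Gamma$. This gives the Koebe space. \qed

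For $j\ge0$ let $\xi_j$ be the proportion of points of $T$ which never enter $T_1$ under $g_{-j}$. Equivalently, $\xi_j$ is the proportion of points of $T_j$ which never enter $T_{j+1}$ under $g$.

\begin{lemma}\label{xi}
$\sum_{j\ge0}\xi_j<\infty$.
\end{lemma}
\pr Let $E_j$ be the set of points of $T$ which enter $T_j$ under $g$. The first entry map to $T_j$ has bounded distortion on each branch, so $|E_{j+1}|\le(1-c\xi_j)|E_j|$. By (S3), $E_j$ contains almost all of $K$. As $|K|>0$, the product $\prod(1-c\xi_j)$ is positive. \qed

In particular $\xi_j\to0$, so almost every $x\in T$ enters $T_1$ under $\Phi$. Let $N(x)$ be the entry time. Let $\nu(x)\ge0$ be the first time at which the $\Phi$-orbit of $x$ lies in a gap.

\begin{lemma}\label{nu}
$\int_T\nu\,dx<\infty$.
\end{lemma}
\pr Let $e(x)$ be the number of iterates of $g$ for which $x\in T$ stays in $D_0\setminus T_1$. By (S3), $e$ is integrable. For $m\ge0$ let $Z_m$ be the set of $x\in T$ which enter $T_m$ without visiting a gap at an earlier time, and let $x_m$ be the entry point. An orbit which has entered $T_m$ stays there at least until it visits a gap. Therefore
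$$\nu(x)=\sum_{m\colon x\in Z_m}e(\lambda^{-m}x_m).$$
By Lemma~\ref{markov}, $Z_m$ is a union of intervals which $x\mapsto x_m$ maps onto $T_m$ with bounded distortion. If $x_m$ lies in a gap of level $m$, then $x\notin Z_{m+1}$. Hence $|Z_{m+1}|\le(1-c)|Z_m|$, and $\int_T\nu\le C\sum_m|Z_m|\int_Te<\infty$. \qed

For a gap $\Gamma$ of level $-j\le0$, define the density of visits $h_\Gamma$ by
$$\int_Yh_\Gamma\,dy=\int_T\#\{0\le t<N(x)\ ;\ \Phi^t(x)\in Y\}\,dx\qquad(Y\subset\Gamma).$$

\begin{lemma}\label{green}
$h_\Gamma\le C\xi_j/|\Gamma|$.
\end{lemma}
\pr By Lemma~\ref{markov}, $h_\Gamma$ is a sum of absolute values of derivatives of inverse branches which are defined on all of $\Gamma$ and have bounded distortion. So $\sup h_\Gamma\le C\inf h_\Gamma$.

If no point of $\Gamma$ ever enters $T_{-j+1}$, then $h_\Gamma=0$, because $N$ is finite almost everywhere. Otherwise some $\Phi^{t_0}$ maps a subinterval of $\Gamma$ diffeomorphically onto $T_{-j+1}$. Let $Y$ be the preimage of $\lambda^{-j+1}K$ under this branch. A $\Phi$-orbit starting in $\lambda^{-j+1}K$ stays in that set, so a point of $Y$ visits $\Gamma$ at most $t_0$ times. There are only three gaps up to scaling. Hence we can take $t_0\le C$ and $|Y|\ge c|\Gamma|$.

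A point of $T$ which visits $\Gamma$ before time $N$ never enters $T_1$ under $g_{-j}$. Therefore $\int_Yh_\Gamma\le t_0\,\xi_j|T|$, and the lemma follows. \qed

\noindent{\em Proof of Theorem A:}\quad
Cutting an orbit at its visits to the gaps gives
$$\int_TN\,dx\le\int_T\nu\,dx+\sum_\Gamma\int_\Gamma h_\Gamma\cdot(1+\nu\circ\Phi)\,dy ,$$
where $\Gamma$ runs over the gaps of level $-j\le 0$. On such a gap $\Phi$ is a diffeomorphism into $T_{-j-1}$ with $|\Phi'|\ge c$. Since $\nu(\lambda x)=\nu(x)$, Lemma~\ref{nu} gives $\int_\Gamma\nu\circ\Phi\le C|\Gamma|$. By Lemmas~\ref{green} and \ref{xi},
$$\int_TN\,dx\le C+C\sum_j\xi_j<\infty.$$
\qed

\section{How to renormalize in the plane: the proof of Theorem B}

Put $\Omega_\tau=U_\tau\times\dz$. Let $\B$ be the real Banach space, with the supremum norm, of quadruples $F=(F_{\sigma\tau})$ of continuous maps
$$F_{\sigma\tau}\colon\ov{\Omega_\tau}\to\cz^2$$
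which are holomorphic in $\Omega_\tau$ and real at real points. One should think of two boxes, labelled by the previous letter of the itinerary. The map $F_{\sigma\tau}$ applies branch $\tau$ in box $\sigma$ and arrives in box $\tau$. For a word $w=w_0\dots w_{j-1}$ put
$$F_{\sigma,w}=F_{w_{j-2}w_{j-1}}\circ\dots\circ F_{w_0w_1}\circ F_{\sigma w_0}.$$
For the empty word this is the identity. Define $F_*\in\B$ by $(F_*)_{\sigma\tau}(x,y)=(g(x),0)$.

Let $F$ be close to $F_*$, and write $F_{\bar\tau\tau}(x,0)=(f_1(x),f_2(x))$. Then $f_1$ has an inverse branch $\psi$ on $\lambda V$ which is close to $\psi_\tau$. Put $\gamma_\tau=f_2\circ\psi$, so that $|\gamma_\tau|\le\|F-F_*\|$. For a constant $\kappa\in(0,1/4)$, to be chosen below, define
$$\Psi_\tau(x,y)=(\lambda x,\ \gamma_\tau(\lambda x)+\kappa y),\qquad (x,y)\in V\times\cz,$$
and
\begin{equation}\label{defR}
(\R F)_{\sigma\tau}=\Psi_\tau^{-1}\circ F_{\sigma,\theta(\tau)}\circ\Psi_\sigma .
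\end{equation}
Write $\theta(\tau)=w_0\dots w_{q-1}$. By Proposition~\ref{cb}, for $F$ close to $F_*$,
\begin{equation}\label{inside}
F_{\sigma,w_0\dots w_{j-1}}\circ\Psi_\sigma\,(U_\tau^+\times2\dz)\subset P_{w_j}\times\tfrac34\dz\qquad(0\le j<q).
\end{equation}
The first coordinate of the final image lies in $\lambda V$. So (\ref{defR}) is well defined, and $\R F_*=F_*$.

All compositions and inversions take place on relatively compact subsets of the domains. Hence $\R$ is an analytic map from a neighbourhood of $F_*$ to the bounded holomorphic maps on the larger sets $U_\tau^+\times2\dz$. By Montel's Theorem, $L=D\R(F_*)\colon\B\to\B$ is a compact operator.

Let $\B_1\subset\B$ be the closed subspace of quadruples of the form $(u_{\sigma\tau}(x),0)$.

\begin{lemma}\label{deriv}
$L\B_1\subset\B_1$. If $\kappa$ is small, the operator induced by $L$ on $\B/\B_1$ has norm at most $1/2$.
\end{lemma}
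\pr Let $F=F_*+(u,v)$ and neglect terms of second order in $(u,v)$. Let $(x_j,y_j)$, $0\le j\le q$, be the orbit of $\Psi_\sigma(x,y)$ which occurs in (\ref{defR}). For $j\ge1$ the coordinate $y_j$ is of first order, so inside $u$ and $v$ it can be replaced by $0$. As $q\ge2$, this gives
$$y_q=v_{\bar\tau\tau}(x_{q-1},0)=\gamma_\tau(x_q).$$
So the second component of $L(u,v)$ vanishes. The first component is
$$\lambda^{-1}(g^{q-1})'(g(\lambda x))\;u_{\sigma0}(\lambda x,\kappa y)\ +\ \mbox{terms which do not depend on }y .$$
This shows that $L\B_1\subset\B_1$. By the Schwarz Lemma, replacing $\kappa y$ by $0$ changes this expression by at most $C\kappa\|u\|$, with $C$ independent of $\kappa$. \qed

Fix such a $\kappa$. Choose $\rho\in(1/2,1)$ such that $L$ has no eigenvalue of modulus $\rho$. Let $\B=E^u\oplus E^s$ be the splitting which corresponds to the spectrum outside and inside the circle of radius $\rho$, and let $\pi^u,\pi^s$ be the projections. Then $E^u$ has finite dimension. Its image in $\B/\B_1$ is zero by Lemma~\ref{deriv}, so $E^u\subset\B_1$.

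By the strong stable manifold theorem \cite[\S5]{HPS}, there is a $C^1$ map $h$ from a neighbourhood of $0$ in $E^s$ to $E^u$, with $h(0)=0$ and $Dh(0)=0$, which has the following property. If $F$ is close to $F_*$ and
\begin{equation}\label{stable}
\pi^u(F-F_*)=h(\pi^s(F-F_*)),
\end{equation}
then all $\R^nF$ are defined and
\begin{equation}\label{conv}
\|\R^nF-F_*\|\le C\rho^n\|F-F_*\|.
\end{equation}

\medskip\noindent{\em Proof of Theorem B:}\quad
Let $t_0=0$, and take $t_1\in\rz$ so that $V$ and $t_1+V$ are disjoint. Use the charts
$$A_\tau(x,y)=(x+t_\tau,\ |b|^{-1/2}y).$$
A H\'enon map $H$ defines the element $F=F(p,b)$ of $\B$ given by
$$F_{\sigma\tau}(x,y)=A_\tau^{-1}HA_\sigma(x,y)=\bigl(p(x+t_\sigma)-t_\tau-b|b|^{-1/2}y,\ \ |b|^{1/2}(x+t_\sigma)\bigr).$$
By the renormalizations of $H$ we mean the elements $\R^nF$.

Let $Q$ be the union of the eight disjoint compact convex sets $t_\sigma+\ov{U_\tau}$ and $t_\sigma+\Delta_\pm$. Define $p_*$ on $Q$ by
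$$p_*(x)=g(x-t_\sigma)+t_\tau\ \mbox{ on }t_\sigma+\ov{U_\tau},\qquad p_*=\beta\ \mbox{ on }t_\sigma+\Delta_\pm .$$
(The discs $\Delta_\pm$ are needed only in Section 8.) If $p$ is close to $p_*$ on $Q$ and $b$ is small, then $F(p,b)$ is close to $F_*$.

Adding a real polynomial $e$ to $p$ adds the element $(e(x+t_\sigma),0)$ of $\B_1$ to $F$. By Mergelyan's Theorem and symmetrization, these elements are dense in $\B_1\supset E^u$. So there is a finite dimensional space $E$ of real polynomials which $\pi^u$ maps isomorphically onto $E^u$. By the Implicit Function Theorem, for each $F$ close to $F_*$ there is $e\in E$ such that $F+e$ satisfies (\ref{stable}), and $e\to0$ as $F\to F_*$.

Choose a real polynomial $p_0$ very close to $p_*$ on $Q$. Let $d_0$ exceed the degrees of $p_0$ and of all elements of $E$. Given $d\ge d_0$, add a tiny non-zero multiple of $x^d$ to $p_0$, and call the result $p_1$. For $0<|b|<b_0$ apply the previous paragraph to $F(p_1,b)$ and put $p=p_1+e$. Then $p$ has degree $d$ and $F(p,b)$ satisfies (\ref{conv}). \qed

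By the choice of $p_0$ and $b_0$, we can make $p$ as close to $p_*$ on $Q$ as we wish.

\section{The invariant Cantor set}

Let $H$ be as in Theorem B and write $F_n=\R^nF$. Let $\Psi_{n,\tau}$ be the coordinate change associated to $F_n$. Define the {\em charts of level $n$} by
$$A_\tau^n=A_\tau\circ\Psi_{0,\tau}\circ\dots\circ\Psi_{n-1,\tau}\colon V\times\cz\to\cz^2 .$$
Let $q_n(\tau)$ be the length of $\theta^n(\tau)$. Since $\theta(\tau)$ ends with $\tau$, (\ref{defR}) gives by induction
\begin{equation}\label{return}
H^{q_n(\tau)}\circ A^n_\sigma=A^n_\tau\circ(F_n)_{\sigma\tau}\quad\mbox{on }\ov{\Omega_\tau}.
\end{equation}
The {\em pieces of level $n$} are the compact sets
$$X_n(\sigma,\tau,j)=H^j\bigl(A^n_\sigma(\ov{\Omega_\tau}\cap\rz^2)\bigr),\qquad0\le j<q_n(\tau).$$

Let $n\ge1$, write $\theta(\tau)=w_0\dots w_{q-1}$ and put $w_{-1}=\sigma$. Write $j=q_{n-1}(w_0)+\dots+q_{n-1}(w_{i-1})+j'$ with $0\le j'<q_{n-1}(w_i)$. By (\ref{return}),
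\begin{equation}\label{factor}
H^j\circ A^n_\sigma=\bigl(H^{j'}\circ A^{n-1}_{w_{i-1}}\bigr)\circ\bigl((F_{n-1})_{\sigma,w_0\dots w_{i-1}}\circ\Psi_{n-1,\sigma}\bigr).
\end{equation}
By (\ref{inside}) it follows that
\begin{equation}\label{nest}
X_n(\sigma,\tau,j)\subset X_{n-1}(w_{i-1},w_i,j').
\end{equation}

\begin{lemma}\label{shrink}
There is $\mu<1$ such that each piece of level $n$ has diameter at most $C\mu^n$.
\end{lemma}
\pr By (\ref{inside}), the second factor in (\ref{factor}) maps $\Omega_\tau$ into a fixed compact subset of $\Omega_{w_i}$. By the Schwarz Lemma it contracts the Kobayashi metric by a uniform factor. Applying (\ref{factor}) $n$ times writes $H^j\circ A^n_\sigma$ as a composition of $n$ such maps and an affine chart. \qed

Each $\omega\in\Sigma$ splits in a unique way into the words $s(0)$ and $s(1)$: one cuts in front of each $0$. The resulting sequence is again in $\Sigma$. So $\omega$ splits in a unique way into words $\theta^n(0)$ and $\theta^n(1)$. Suppose that the origin is at place $j$ of a word $\theta^n(\tau)$ which is preceded by $\theta^n(\sigma)$. Then we associate the piece $X_n(\sigma,\tau,j)$ to $\omega$. This piece is a locally constant function of $\omega$. By (\ref{nest}) and Lemma~\ref{shrink} these pieces shrink to a point $\pi(\omega)$, and $\pi$ is continuous. Put $X=\pi(\Sigma)$.

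\begin{prop}\label{cantor}
The map $\pi$ conjugates the shift on $\Sigma$ to $H|X$. Each piece of level $n$ lies within distance $C\mu^n$ of $X$.
\end{prop}
\pr Let $\omega'$ be the shift of $\omega$, and let $X_n(\sigma,\tau,j)$ be the piece of $\omega$. If $j+1<q_n(\tau)$, then $H(\pi(\omega))$ and $\pi(\omega')$ both lie in $X_n(\sigma,\tau,j+1)$. Otherwise both lie in $A^n_\tau(V\times\ov\dz)\cap\rz^2$, which is contained in $X_{n-1}(\tau,0,0)$. Letting $n\to\infty$ gives $H(\pi(\omega))=\pi(\omega')$.

The pieces of level $0$ are disjoint, so $\pi(\omega)$ determines $\omega_0$. As $H$ is invertible, it determines all of $\omega$. Hence $\pi$ is a homeomorphism onto $X$.

Finally, the word $w_{i-1}w_i$ in (\ref{nest}) is never $11$, so it occurs in $\Sigma$. Hence the piece on the right in (\ref{nest}) meets $X$. \qed

\section{The proof of Theorem C}

It remains to show that the basin of $X$ has positive area. We first arrange the orbits of $\Phi$ into rounds.

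Let $J'\subset T\setminus T_1$ be a component of the domain of the first entry map of $\Phi$ to $T_1$, and let $N\ge1$ be its entry time. For $r\ge0$ put
$$J=\lambda^rJ',\qquad M(J)=N+r,\qquad G_J=\lambda^{-r-1}\Phi^N\colon J\to T .$$
The intervals $J$ are disjoint. By Theorem A they fill $T$ up to measure zero, and
\begin{equation}\label{mean}
\sum_JM(J)\,|J|<\infty .
\end{equation}
By Lemma~\ref{entry}, $G_J^{-1}$ extends to a diffeomorphism on $T'$. Its image lies in $T$, because $T$ is nice. By Lemma~\ref{schwarz} it extends to a univalent map $\cz_{T'}\to\cz_T$. The Koebe Theorem now gives
\begin{equation}\label{koebe}
|G_J'|\ge c,\qquad|G_J''|\le C|G_J'|^2,\qquad|J|\le C\,{\rm dist}(J,\partial T).
\end{equation}
Since $\ov T\subset T'$, the Schwarz Lemma shows that $G_J$ expands the Poincar\'e metric of $\cz_{T'}$ by a factor at least $1+c$.

Put $S_n=(1-n^{-2})T$. A {\em horizontal curve of level $n$} is the image, under $A^n_0$ or $A^n_1$, of the graph of a function $\eta\colon S_n\to\rz$ with $\|\eta\|_{C^2}\le\rho^{n/2}$.

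\begin{lemma}\label{step}
There is $\varepsilon\in(0,1/4)$ such that the following holds for all large $n$. Take a horizontal curve of level $n$ and an interval $J=\lambda^rJ'\subset S_n$ with $M(J)\le\varepsilon n$. Put $n'=n+r+1$. Then there is an interval $\tilde J\subset J$ such that
\begin{enumerate}
\item $|\tilde J|\ge(1-Cn^{-2})|J|$;
\item a positive iterate of $H$ maps the part of the curve over $\tilde J$ onto a horizontal curve of level $n'$, and until then the orbit stays in pieces of level at least $n/2$;
\item the induced map $\tilde G\colon\tilde J\to S_{n'}$ satisfies $\|\tilde G-G_J\|_{C^2}\le C\rho^{3n/4}$.
\end{enumerate}
\end{lemma}
\pr Write $M=M(J)$. We follow the orbit of $x\in J$ in rescaled coordinates, starting at level $n$, by means of three operations.
\begin{itemize}
\item If $x\in\lambda T$, replace $x$ by $x/\lambda$ and raise the level by one.
\item Otherwise, if $x\in I^\tau$, apply $g$.
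\item If $x$ lies in a gap, replace $x$ by $\lambda x$, lower the level by one, and then apply $g$.
\end{itemize}
We stop on reaching level $n'$. By Lemma~\ref{markov} the sequence of operations is the same for all $x\in J$, and their composition is $G_J$. It consists of $N$ applications of $g$, at most $N$ lowerings and at most $N+r+1$ raisings. So there are $m\le3M+1$ elementary maps, all at levels at least $n-M$.

Extend the elementary maps to the {\em model maps}
$$(x,y)\mapsto(x/\lambda,y/\kappa),\qquad(x,y)\mapsto(g(x),0),\qquad(x,y)\mapsto(\lambda x,\kappa y).$$
Since $N\ge1$, their composition is $(x,y)\mapsto(G_J(x),0)$.

Now replace each model map by the corresponding {\em actual map}
$$\Psi_{j,\sigma}^{-1},\qquad(F_j)_{\sigma\tau},\qquad\Psi_{j-1,\sigma}.$$
Here $j$ is the current level and $\sigma$ the current box, which becomes $\tau$ after an application of $(F_j)_{\sigma\tau}$. Call the composition $\mathcal F$. The first and third maps are changes of chart, and by (\ref{return}) the second is an iterate of $H$. So wherever $\mathcal F$ is defined it represents an iterate of $H$, from a chart of level $n$ to a chart of level $n'$. The intermediate points lie in pieces of level at least $n-M$.

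There are constants $r_0>0$ and $\Lambda\ge2$ with the following property. On the $r_0$-neighbourhood in $\cz^2$ of $\ov{\lambda T}\times\{0\}$, $\ov{I^\tau}\times\{0\}$ and $\ov T\times\{0\}$ respectively, both the model map and the actual map are holomorphic, and the derivative of the model map is at most $\Lambda$. By (\ref{conv}), the two maps differ there by at most $C\rho^{n-M}$.

Let $\mathcal N$ be the neighbourhood of $\ov J\times\{0\}$ in $\cz^2$ of radius $r_0\Lambda^{-m}/2$. By induction on the number of maps, $\mathcal F$ is defined on $\mathcal N$ and
$$|\mathcal F(x,y)-(G_J(x),0)|\le Cm\Lambda^m\rho^{n-M},$$
provided the right hand side is less than $r_0/2$. Take $\varepsilon$ so small that $\Lambda^{9\varepsilon}\rho^{-\varepsilon}<\rho^{-1/8}$. Then for large $n$ this proviso holds, and the radius of $\mathcal N$ exceeds $2\rho^{n/2}$. Cauchy's estimates give
\begin{equation}\label{close}
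\bigl\|\mathcal F(x,\eta(x))-(G_J(x),0)\bigr\|_{C^2(J)}\le C\rho^{3n/4}.
\end{equation}

Let $\tilde G(x)$ be the first coordinate of $\mathcal F(x,\eta(x))$. By (\ref{koebe}) and (\ref{close}), $\tilde G$ is a diffeomorphism whose inverse has bounded $C^2$ norm. As $n'\le2n$, we have $\tilde G(J)\supset S_{n'}$. Put $\tilde J=\tilde G^{-1}(S_{n'})$. The first assertion follows from the bounded distortion of $G_J$. The image of the graph of $\eta$ over $\tilde J$ is a graph over $S_{n'}$ with $C^2$ norm at most $C\rho^{3n/4}$. This is less than $\rho^{n'/2}$, because $n'\le(1+\varepsilon)n+1$. \qed

\noindent{\em Proof of Theorem C:}\quad
By the last inequality in (\ref{koebe}), the intervals $J$ which are not contained in $S_n$ have total length at most $Cn^{-2}$. So the intervals $\tilde J$ of Lemma~\ref{step} cover $S_n$ except for a set of measure at most
$$\varepsilon_n=Cn^{-2}+\sum_{M(J)>\varepsilon n}|J| .$$
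By (\ref{mean}), $\sum_n\varepsilon_n<\infty$.

For large $n$, the maps $\tilde G$ satisfy $|\tilde G''|\le C|\tilde G'|^2$ and expand the Poincar\'e metric of $\cz_{T'}$ by a factor at least $1+c/2$. On $T$ this metric is comparable to the Euclidean one. Hence all compositions of such maps have uniformly bounded distortion.

Take $n_0$ large and start with a curve $\eta\equiv y_0$ of level $n_0$, where $|y_0|\le\rho^{n_0/2}$. Apply Lemma~\ref{step} to this curve, then to each of the resulting curves, and so on. This gives a tree of nested intervals $W\subset S_{n_0}$. Each $W$ has a level $n(W)$ and is mapped onto $S_{n(W)}$ with bounded distortion. Its children have higher levels, and they cover $W$ except for a set of measure at most $C\varepsilon_{n(W)}|W|$. Intervals of the same level are disjoint. So the set of points which belong to intervals of every generation has measure at least
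$$|S_{n_0}|\Bigl(1-C\sum_{n\ge n_0}\varepsilon_n\Bigr)\ge|S_{n_0}|/2 .$$

The orbit of the corresponding point $z$ of the curve passes through pieces whose levels tend to infinity. By Proposition~\ref{cantor}, $\omega(z)\subset X$. Since $X$ is minimal, $\omega(z)=X$. The basin of $X$ is a Borel set and the chart $A^{n_0}_0$ is a diffeomorphism. By Fubini's Theorem in $y_0$, the basin has positive area. \qed

\section{The proof of the Main Theorem}

Take $H$ as in Theorem B, with $p$ close to $p_*$ on $Q$ and with $b$ small. By Theorem C, only the third property remains to be proved.

Let $Y=\{y\in\cz\ ;\ |y|<|b|^{-1/2}\}$. Since $p_*=\beta$ on the discs $t_\sigma+\Delta_\pm$, the map $H$ sends each of the four sets $(t_\sigma+\Delta_\pm)\times Y$ into a compact subset of the interior of $\Delta_+\times Y$. By the Schwarz Lemma they are all attracted to one attracting fixed point, which is real. Let $\mathcal S\subset\rz^2$ be its basin.

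Consider the four open rectangles
$$B_{\sigma\tau}=(t_\sigma+I^\tau)\times(Y\cap\rz).$$
By (\ref{inside}) their union contains $X$. Because $g(\partial I^\tau)\subset\{\pm\beta\}$, the vertical sides of each rectangle are mapped into the sets $(t_\tau+\Delta_\pm)\times Y$. So these sides lie in $\mathcal S$.

\begin{lemma}\label{conn}
Let $O$ be a connected subset of one of the rectangles, disjoint from $\mathcal S$. Suppose that $O$ contains a point whose forward orbit stays in $\bigcup B_{\sigma\tau}$. Then each $H^i(O)$, $i\ge0$, is contained in a single rectangle.
\end{lemma}
\pr If $H^i(O)$ lies in a rectangle, then $H^{i+1}(O)$ lies in the strip $\rz\times(Y\cap\rz)$. It is connected, meets one of the rectangles, and avoids the vertical sides of that rectangle. So it is contained in that rectangle. \qed

\noindent{\em Conclusion of the proof of the Main Theorem:}\quad
Let $O$ be a small disc around $z=\pi(\omega)\in X$, and suppose that $O$ is disjoint from $\mathcal S$. By Lemma~\ref{conn}, all points of $O$ have the same forward itinerary. Since $X$ is minimal, $H^m(z)\in O$ for some $m>0$. Then the sequence $\omega_0\omega_1\dots$ is periodic, which is impossible in $\Sigma$. So $z\in\ov{\mathcal S}$. \qed

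\begin{remark}\label{wand}
{\rm Suppose that the basin of $X$ is dense in some open set. That set is then disjoint from $\mathcal S$. A forward image of it contains a disc $O$ to which Lemma~\ref{conn} applies, with the distinguished point in the basin of $X$. The itinerary of this point is not eventually periodic, so the sets $H^i(O)$ are pairwise disjoint. Hence either the basin of $X$ is nowhere dense, or $H$ has a wandering open set inside the rectangles. For period doubling H\'enon maps, wandering domains were excluded by Ou \cite{Ou}. We do not know whether they can occur for the maps constructed here.}
\end{remark}

\end{document}
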